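\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand*\Z{\mathbf Z}
\newcommand*\Q{\mathbf Q}
\newcommand*\R{\mathbf R}
\newcommand*\C{\mathbf C}
\newcommand*\cH{\mathcal H}
\newcommand*\cM{\mathcal M}
\newcommand*\cO{\mathcal O}
\newcommand*\cP{\mathcal P}
\newcommand*\cT{\mathcal T}
\newcommand*\fb{\mathfrak b}
\newcommand*\GL{\mathrm{GL}^+(2,\R)}
\newcommand*\SLZ{\mathrm{SL}(2,\Z)}
\newcommand*\Lrel{L^{\mathrm{rel}}}
\newcommand\mat[4]{\bigl(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\bigr)}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{Theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem*{Remark}{Remark}

\begin{document}

\title[Gothic and arabesque Teichm\"uller curves]
{Gothic and arabesque Teichm\"uller curves of large discriminant}
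\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Five infinite series of primitive Teichm\"uller curves are known in
fixed genus. The irreducible components have been determined for three
of them. We determine them for the other two, the gothic and arabesque
series, for all sufficiently large discriminants $D$.

There is one gothic curve for each ideal of norm $6$ in the quadratic
order of discriminant $D$, as predicted by M\"oller and Torres-Teigell.
There are three, two or one arabesque curves according as $D$ is $1$,
$0$ or $2$ modulo $3$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Calta \cite{Ca} and McMullen \cite{Mc03} found infinitely many primitive
Teichm\"uller curves in the stratum $\cH(2)$. Four more such series have
appeared since. Two lie in the Prym loci of $\cH(4)$ and $\cH(6)$
\cite{Mc06}. The others lie in the gothic locus
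$\Omega G\subset\cH(2,2,2)$ of McMullen--Mukamel--Wright \cite{MMW} and
in a locus $\Omega A\subset\cH(3,3)$ of
Eskin--McMullen--Mukamel--Wright \cite{EMMW}, whose curves are called
arabesque. See \cite{Mc23} for a survey.

Each series is indexed by a discriminant $D$, and the first question is
how many curves share a given $D$. In $\cH(2)$ it was answered by
Hubert--Leli\`evre \cite{HuLe} when $D$ is the square of a prime, and by
McMullen \cite{Mc05} in general. Lanneau--Nguyen \cite{LaNg1,LaNg2}
answered it in the Prym loci.

For the last two series the question has remained open. M\"oller and
Torres-Teigell \cite{MoTT} split the gothic curve $G_D$ into subcurves
$G_D(\fb)$, indexed by the ideals of norm $6$. They write that they
``strongly suspect'' these subcurves to be irreducible.

\subsection{Main results}

A discriminant is a positive integer $D\equiv0,1\bmod4$, possibly a
square, and $\cO_D$ is the quadratic order of discriminant $D$. Let
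$\Omega G_D$ and $\Omega A_D$ be the sets of eigenforms of discriminant
$D$ in the two loci (\S\,\ref{sec:disc}). For nonsquare $D$, these are
the Veech surfaces whose group of absolute periods has $\cO_D$ as its
ring of real multipliers. Their $\GL$-orbits correspond to the
Teichm\"uller curves of discriminant $D$.

\begin{Theorem}\label{thm:G}
For all large enough $D$, the orbits in $\Omega G_D$ are in bijection
with the ideals of norm $6$ in $\cO_D$. Their number is\\
\textbullet\enspace $4$ if $D\equiv1\bmod24$,\\
\textbullet\enspace $2$ if $D\equiv4,9,16\bmod24$,\\
\textbullet\enspace $1$ if $D\equiv0,12\bmod24$,\\
and $0$ otherwise. In particular the curves $G_D(\fb)$ are irreducible.
\end{Theorem}

\begin{Theorem}\label{thm:A}
For all large enough $D$, the orbits in $\Omega A_D$ are in bijection
with the ideals $\fb$ such that $3\cO_D\subset\fb\subsetneq\cO_D$. Their
number is $2+\bigl(\frac D3\bigr)$.
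\end{Theorem}

These theorems classify all but finitely many of the Teichm\"uller
curves in the two loci. We do not treat small discriminants, and our
threshold for $D$ is not effective.

\subsection{Side results}\mbox{}

\textbullet\enspace\textbf{Square-tiled surfaces.}
Call a square-tiled surface reduced if its relative periods generate
$\Z^2$.

\begin{Corollary}\label{cor:sts}
Let $n$ be large enough. If $n$ is odd, neither locus contains a reduced
$n$-square-tiled surface. If $n$ is even, the number of $\SLZ$-orbits of
such surfaces is as follows.

In $\Omega G$ it is $1$, $2$ or $4$ according as none, one or both of
the conditions $n\equiv4\bmod8$ and $n\equiv\pm3\bmod9$ hold.

In $\Omega A$ it is $1$ if $3\nmid n$, it is $3$ if
$n\equiv\pm3\bmod9$, and it is $2$ if $9\mid n$.
\end{Corollary}

\textbullet\enspace\textbf{Euler characteristics.}
For nonsquare $D$, the number $\chi(G_D(\fb))$ is computed in
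\cite[Theorem~1.1]{MoTT}, and does not depend on $\fb$. By
Theorem~\ref{thm:G}, for large $D$ it is the Euler characteristic of
each individual Teichm\"uller curve in $G_D$.

\subsection{Methods}

We follow the plan of \cite{HuLe}. There, an invariant records the
position of distinguished points relative to the periods. Surfaces are
described by the dimensions of their cylinders, and surfaces with the
same invariant are linked by reading these dimensions in a second
direction.

Here the surfaces are slit tori with three cylinders attached. Removing
two cylinders in a second direction leaves a surface of genus two. In
the gothic case it is the three-square surface of \cite{HuLe}, and the
position of its Weierstrass points tells us which changes of parameters
are allowed. In the arabesque case it is a double cover of a torus.

We do not enumerate cylinder diagrams. Instead we apply the theorem of
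Eskin--Mirzakhani--Mohammadi in a finite cover of the locus. This brings
each orbit of large discriminant into a prescribed open set and
congruence class, and is the only ineffective step. A bounded number of
moves and an elementary sieve finish the proof.

\subsection{Related works}

Our integer coordinates and moves are modelled on the prototypes and
butterfly moves of \cite{Mc05}, also used in \cite{LaNg1,LaNg2}. The use
of coprime numbers in short intervals to connect prototypes comes from
\cite{Mc05} as well. Duryev \cite{Du} used orbit closure theory, through
illumination, to classify certain orbits of large torsion order in
$\cH(1,1)$.

The gothic invariant, and the lower bound it gives, are due to
\cite{MoTT}. The normal forms of \S\,\ref{sec:normal} are those of the
classical theory of Humbert surfaces; compare \cite{GrHu}. Hexagonal
presentations of gothic surfaces, like the one in
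appendix~\ref{app}, appear in \cite{MMW,MoTT}.

\section{Background}

For $u,v\in\C$ we write $u\wedge v=\operatorname{Im}(\bar uv)$. The
principal congruence subgroup $\Gamma(6)<\SLZ$ acts transitively on the
primitive vectors of any given class modulo $6$; we use this repeatedly.

\subsection{The two loci}

Take a flat sphere with four cone points of angles $a_i\pi/3$, where
$(a_i)=(1,1,1,9)$ or $(1,1,2,8)$. Its holonomy cover has degree $6$ and
is a translation surface of genus $4$, called a \textbf{cyclic form} of
type $(a_i)$.

\begin{Theorem*}[\cite{MMW,EMMW}]
For each of the two types, the smallest closed $\GL$-invariant set
containing the cyclic forms is an irreducible variety of dimension $4$.
In period coordinates it is locally a finite union of linear subspaces
defined over $\Q$, on which the intersection form is nondegenerate.
\end{Theorem*}

The first variety is $\Omega G$ and the second is $\Omega A$. We write
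$\cM$ for either one. ``Orbit'' and ``invariant set'' refer to $\GL$.

\subsection{Closed invariant sets}

By \cite[Theorem~2.2]{EMM}, a closed invariant subset of a stratum is a
finite union of affine invariant submanifolds. By \cite{AEM}, the
tangent space of such a submanifold has symplectic image in absolute
cohomology. The tangent spaces of $\cM$ inject in absolute cohomology,
so a proper affine invariant submanifold of $\cM$ has dimension $2$.
Hence:

\begin{Lemma}\label{lem:EMM}
A proper closed invariant subset of $\cM$ is a finite union of closed
orbits.
\end{Lemma}

Remove from $\cM$ the self-intersection points and the surfaces with a
nontrivial translation automorphism. Both sets are closed, invariant and
proper (for the second, see \S\,\ref{sec:model}). What remains is a
connected manifold $\cM^\circ$. We have removed only finitely many
orbits, and they play no role for large $D$.

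\subsection{Lattices of periods, discriminant}\label{sec:disc}

Let $(X,\omega)\in\cM^\circ$, with set of zeros $\Sigma$. A cycle defines
a linear form on the tangent space of $\cM$. Let $L\subset\Lrel$ be the
groups of linear forms defined by $H_1(X;\Z)$ and $H_1(X,\Sigma;\Z)$.
They are lattices of rank $4$, and form local systems on $\cM^\circ$.
Integration gives a homomorphism $\omega\colon L\to\C$.

The area is a positive multiple of a primitive element
$\Theta\in\bigwedge^2L$. Its inverse is a symplectic form on
$L\otimes\Q$, to which the word self-adjoint will refer.

Consider the self-adjoint endomorphisms $T$ of $L$ such that
$\omega\circ T=\lambda\omega$ for some $\lambda\in\R$. The transpose of
$T$ acts by $\lambda$ on the symplectic plane spanned by
$\operatorname{Re}\omega$ and $\operatorname{Im}\omega$, and by a scalar
$\lambda'$ on the orthogonal plane. So these endomorphisms form a
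discrete subring of $\R\times\R$, equal to $\Z$ or to an order $\cO_D$.

In the second case $(X,\omega)$ is an \textbf{eigenform of discriminant
$D$}. Choose a generator $T$ of $\cO_D$ with $\lambda-\lambda'=\sqrt D$.
It is unique up to adding an integer. Its class in
\[
\cT=\{\text{self-adjoint endomorphisms of }L\}/\Z
\]
is a primitive vector, which we call the \textbf{operator} of the
eigenform.

The eigenforms are the Veech surfaces of $\cM$, and those of a given
discriminant form finitely many closed orbits
\cite[Theorem~1.7]{MMW}, \cite[\S\,7]{EMMW}. In the gothic case, our
definition says that $\cO_D$ acts by real multiplication on the
$(1,6)$-polarized Prym surface, with $\omega$ as an eigenform. This is
the definition used in \cite{MoTT}.

Let $(u_1,u_2,u_3,u_4)$ be a basis of $L\otimes\Q$ in which
$\Theta=u_1\wedge u_2+h\,u_3\wedge u_4$. After subtracting a scalar, a
self-adjoint $T$ is given by
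\begin{equation}\label{eq:T}
\begin{aligned}
Tu_1&=eu_1+h(du_3-bu_4), &\qquad Tu_3&=au_1+bu_2,\\
Tu_2&=eu_2+h(-cu_3+au_4), & Tu_4&=cu_1+du_2.
\end{aligned}
\end{equation}
We call $(a,b,c,d,e)$ the \textbf{coordinates} of $T$ in this basis, and
$\mat abcd$ its matrix. Since $T^2=eT+h(ad-bc)$, we have
\[
D=e^2+4h(ad-bc),\qquad \lambda=(e+\sqrt D)/2.
\]

\section{Specific tools}

\subsection{Slit tori}\label{sec:model}

Let $\xi=(\alpha,\beta,\gamma,\delta)\in\C^4$, with
$\alpha\wedge\beta>0$ and $\gamma\wedge\delta>0$. Put
$\Lambda=\Z\alpha+\Z\beta$.

Think of $\gamma$ as pointing to the right, so that a slit parallel to
$\gamma$ has a lower and an upper lip. A \textbf{tube} $(\gamma,\delta)$
is the parallelogram spanned by these vectors, with its two
$\delta$-sides identified. A tube goes from a slit $I$ to a slit $I'$ if
its bottom side is glued to the lower lip of $I$, and its top side to
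the upper lip of $I'$. We define a surface $S(\xi)$.

\textbullet\enspace\textbf{Gothic case.}
In $\C/\Lambda$, cut a slit $I_0$ of vector $2\gamma$ centered at
$\alpha/2$. Cut slits $I_1$, $I_2$ of vector $\gamma$ centered at
$\beta/2$, $(\alpha+\beta)/2$. Attach a tube $(2\gamma,2\delta)$ from
$I_0$ to $I_0$, and tubes $(\gamma,\delta)$ from $I_1$ to $I_2$ and from
$I_2$ to $I_1$.

\textbullet\enspace\textbf{Arabesque case.}
In each of two copies of $\C/\Lambda$, cut the slit $[0,2\gamma]$; call
these slits $I_1$, $I_2$. Attach a tube $(2\gamma,2\delta)$ from $I_2$
to $I_1$. Attach a tube $(\gamma,\delta)$ from the left half of $I_1$ to
the left half of $I_2$, and likewise for the right halves.

Let $\cP$ be the open set of $\xi$ for which the slits are embedded and
disjoint. It is connected, since one can always shorten $\gamma$.

\begin{Proposition}\label{prn:model}
For every $\xi\in\cP$, the surface $S(\xi)$ belongs to $\cM$.
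\end{Proposition}

The proof, by cutting and pasting, is in appendix~\ref{app}. If $\gamma$
is parallel to no vector of $\Lambda$, the tubes are the only cylinders
in its direction. A translation automorphism then fixes the saddle
connection at the bottom of the large tube, so it is trivial.

The set $\cP^\circ=S^{-1}(\cM^\circ)$ is the complement of a proper
analytic subset of $\cP$, so it is connected. The map
$S\colon\cP^\circ\to\cM^\circ$ is a local isomorphism, linear in period
coordinates. We regard $\alpha,\beta,\gamma,\delta$ both as complex
numbers and as a basis of $L\otimes\Q$.

\textbf{Notation.} The following table lets us treat both loci at once.
\[
\begin{array}{l|cccc|ccccc}
 &\eta&j&k&s&p&q&\sigma&t&\ell\\ \hline
\text{gothic}&2\delta&1&3&3&\alpha&\beta+3\gamma&\delta+\alpha/2&6&1\\
\text{arabesque}&3\delta&2&1&2&\alpha&\beta&3\delta&1&3
\end{array}
\]
Note that $s=jk$. Put also
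\[
\kappa=\eta+j\beta,\qquad \rho=\alpha-s\gamma .
\]
The area is $\alpha\wedge\beta+6\gamma\wedge\delta$ in the gothic case,
and $2\alpha\wedge\beta+6\gamma\wedge\delta$ in the arabesque case.

\begin{Lemma}\label{lem:lattice}
The lattice $L$ has basis $(p,q,\gamma,\sigma)$. The lattice $\Lrel$ has
basis $(p/2,q/2,\gamma,\sigma)$ in the gothic case and
$(p,q,\gamma,\sigma/3)$ in the arabesque case. Moreover
\[
\Theta=p\wedge q+t\,\gamma\wedge\sigma
=\alpha\wedge\beta+k\,\gamma\wedge\eta
=\rho\wedge\beta+k\,\gamma\wedge\kappa .
\]
\end{Lemma}

\begin{proof}
Closed curves that stay in one slit torus or in one tube generate
$\Lambda+\Z\gamma$.

In the gothic case, crossing a small tube adds $\delta$ to the period
and displaces the point of $\C/\Lambda$ by $\alpha/2$. Crossing the
large tube adds $2\delta$. So the remaining generator of $L$ is
$\delta+\alpha/2$. The zeros are the ends of the slits, and paths
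between them add the generators $\alpha/2$ and $(\beta+\gamma)/2$.

In the arabesque case, a curve that goes to the other torus and comes
back adds $0$ or $\pm3\delta$. A path between the two zeros adds
$\delta$.

The formulae for $\Theta$ follow by expanding.
\end{proof}

\subsection{Parameters for eigenforms}\label{sec:param}

The \textbf{integral coordinates} of $T\in\cT$ are its coordinates in
the basis $(p,q,\gamma,\sigma)$. They identify $\cT$ with $\Z^5$. The
\textbf{flat coordinates} are those in the basis
$(\alpha,\beta,\gamma,\eta)$.

The two agree in the arabesque case. In the gothic case, \eqref{eq:T}
shows that integral coordinates $(a,b,c,d,e)$ correspond to flat
coordinates
\begin{equation}\label{eq:change}
(a,\ b,\ 2c-e+3b,\ 2d,\ e-6b).
\end{equation}
In both cases, the flat coordinates of a primitive $T$ are integers with
no common odd prime factor.

Suppose $S(\xi)$ is an eigenform with flat coordinates $(a,b,c,d,e)$.
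Then
\begin{equation}\label{eq:eigen}
\lambda\gamma=a\alpha+b\beta,\qquad \lambda\eta=c\alpha+d\beta .
\end{equation}
Here $\lambda\neq0$, since otherwise all five coordinates would vanish.
So $ad-bc>0$, that is $|e|<\sqrt D$, and
\begin{equation}\label{eq:ratio}
\frac{k\,\gamma\wedge\eta}{\alpha\wedge\beta}
=\frac{\sqrt D-e}{\sqrt D+e}.
\end{equation}

Conversely, take a quintuple with $ad-bc>0$. Then \eqref{eq:eigen}
determines $\xi$ up to $\GL$, and $\omega\circ T=\lambda\omega$ holds.
We call the quintuple \textbf{admissible} if $\xi\in\cP$. An admissible
quintuple thus determines an orbit.

\subsection{Changing the parameters}

Some changes clearly leave $S(\xi)$ unchanged. One can replace $\delta$
by $\delta+\gamma$. One can also replace $(\alpha,\beta)$ by another
positive basis of $\Lambda$, provided that in the gothic case the class
of $\alpha$ modulo $2\Lambda$ is kept. Other changes appear when one
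looks in the direction $\beta$.

\begin{Proposition}\label{prn:second}
Suppose that
\begin{equation}\label{eq:star}
\gamma\wedge\beta>0,\qquad\rho\wedge\beta>0,\qquad\gamma\wedge\eta>0 .
\end{equation}
Then $\xi\in\cP$. Among such parameters, $S(\xi)$ depends only on
$\rho$, on $\beta$, on the lattice $\Lambda'=\Z\gamma+\Z\kappa$, and
on\\
\textbullet\enspace the class of $\gamma+\kappa$ modulo $2\Lambda'$, in
the gothic case;\\
\textbullet\enspace the class of $\kappa$ modulo $3\Lambda'$, in the
arabesque case.
\end{Proposition}

\begin{proof}
\emph{Gothic case.} Translating $I_0$ and $I_1$ in the direction $\beta$
sweeps out annuli $Q_0$ and $Q_1$ in $\C/\Lambda$. They are embedded and
disjoint, since $\alpha\wedge\beta>3\gamma\wedge\beta>0$. The slit $I_2$
is the middle half of $I_0$ translated by $\beta/2$. So $\xi\in\cP$.

The complement of the annuli consists of two cylinders of circumference
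$\beta$. Each has one saddle connection on each boundary, and is crossed
by a saddle connection of vector $(\rho-\beta)/2$. Remove these
cylinders from $S(\xi)$, and glue the two $\beta$-sides of each $Q_i$ to
each other. We get a surface $Y$ with two seams of vector $\beta$. To
recover $S(\xi)$, open the seams and insert the two identical cylinders
crosswise.

In $Y$, the annulus $Q_0$ and the large tube form the torus
$\C/(\Z2\gamma+\Z\kappa)$, slit along $I_2$. The annulus $Q_1$ and the
small tubes form one tube $(\gamma,\kappa)$ from $I_2$ to $I_2$. So $Y$
is the L-shaped surface in $\cH(2)$ made of three parallelograms of
sides $\gamma$, $\kappa$. It covers $\C/\Lambda'$.

The Weierstrass points of $Y$ are the zero, the three centers of the
parallelograms, and two more points. One of these is the midpoint of the
$\kappa$-side of the tube. The other is the translate by $\gamma$ of the
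center of $I_2$. These two are exactly the centers of the seams. Thus
the seams are centered at the two regular Weierstrass points that are
alone above their half-period.

There are three surfaces in $\cH(2)$ tiled by three squares, and they
form one $\SLZ$-orbit \cite[appendix~A]{HuLe}. Assign to each the
half-period that lies under three Weierstrass points. This map is
equivariant, so it is a bijection onto the three nonzero half-periods.
Hence $Y$ is determined by $\Lambda'$ and by $(\gamma+\kappa)/2$ modulo
$\Lambda'$. The seams and the cylinders are then determined by $\beta$
and $\rho$.

\emph{Arabesque case.} Let $Q_i$ be the annulus swept out by $I_i$ in
the direction $\beta$. It is embedded, since
$\alpha\wedge\beta>2\gamma\wedge\beta>0$. Its complement in the torus is
a cylinder of circumference $\beta$, crossed by a saddle connection of
vector $\rho$. Form $Y$ as before. This time $S(\xi)$ is recovered by
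inserting a cylinder between the two lips of each seam.

In $Y$, the annulus $Q_2$, the large tube and $Q_1$ are stacked into one
cylinder $C$ of circumference $2\gamma$. It is crossed by the vector
$2w$, where
\[
w=\beta+\delta=(\kappa+\beta)/3 .
\]
Cut $C$ along the two segments of vector $2w$ that start at the end and
at the middle of $I_2$. Each half of $C$, together with one small tube,
is a copy of $\C/\Lambda'$ slit along $[-w,w]$.

So $Y$ is the double cover of $\C/\Lambda'$ branched at $\pm w$ whose
monodromy is the intersection number modulo $2$ with $[-w,w]$. If
$\kappa$ changes by an element of $3\Lambda'$, the branch points do not
move, and the relative homology class of this path changes by an element
of $2\Lambda'$. So the cover does not change.

The seams are lifts of $[-w,-w+\beta]$ and $[w-\beta,w]$. They are
exchanged by a lift $J$ of $z\mapsto-z$. This $J$ has two fixed points
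in $C$, and it swaps the two small tubes and the two zeros. The other
lift has six fixed points. Hence the cover determines $J$. There are two
$J$-invariant pairs of lifts of the segments, and the deck
transformation exchanges them. So $Y$ with its seams is determined up to
isomorphism.
\end{proof}

\subsection{Moves}\label{sec:moves}

We express these changes in flat coordinates.

\textbullet\enspace\textbf{Move A.} Keep $e$. Multiply $\mat abcd$ on
the right by an element of $\pm\Gamma(6)$, or add to its second row a
multiple of six times its first row.

This changes the basis of $\Lambda$, or twists the tubes. So it
preserves admissibility and the orbit.

For the second move, \eqref{eq:T} gives
\[
(T-sa)\gamma=a\rho+b\beta,\qquad
(T-sa)\kappa=c\rho+\bigl(d+j(e-sa)\bigr)\beta .
\]
So the coordinates of $T$ in the basis $(\rho,\beta,\gamma,\kappa)$ are
$(a,b,c,d^*,e^*)$, where
\begin{equation}\label{eq:dual}
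d^*=d+j(e-sa),\qquad e^*=e-2sa,\qquad
ad^*-bc=\frac{D-(e^*)^2}{4k}.
\end{equation}

\textbullet\enspace\textbf{Move B.} Keep $e^*$. Multiply $\mat abc{d^*}$
on the left by an element of $\Gamma(6)$. Recover the new $d$ and $e$
from \eqref{eq:dual}.

Call a quintuple \textbf{small} if $0<a\leqslant\sqrt D/24$ and
$|e|\leqslant\sqrt D/2$. Then $|e^*|<\sqrt D$.

\begin{Lemma}\label{lem:B}
Two small quintuples related by move B are admissible and determine the
same orbit.
\end{Lemma}

\begin{proof}
Let $\xi$ be given by the first quintuple. By \eqref{eq:eigen}, the
conditions \eqref{eq:star} read $a>0$, $\lambda-sa>0$ and $|e|<\sqrt D$.
They hold, because $\lambda-sa=(e^*+\sqrt D)/2$.

The move replaces $(\gamma,\kappa)$ by a basis of $\Lambda'$ congruent
to it modulo $6$, and keeps $\rho$ and $\beta$. Denote the new data by
primes. From $(\lambda-sa)\gamma'=a'\rho+b'\beta$ and $a'>0$ we get
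$\gamma'\wedge\beta>0$. Hence
$\alpha'\wedge\beta=(\rho+s\gamma')\wedge\beta>0$. The new data satisfy
\eqref{eq:eigen}, and $|e'|<\sqrt D$, so $\gamma'\wedge\eta'>0$.
Proposition~\ref{prn:second} gives $S(\xi')=S(\xi)$.
\end{proof}

Both moves preserve $D$, the class of $e$ modulo $12s$, and the class of
the matrix $\mat abcd$ modulo $6$ up to sign.

\section{Results}

We now define the invariant and state the steps of the classification.
The proofs are in the next two sections.

\subsection{Invariant}\label{sec:inv}

To an eigenform of discriminant $D$ we attach an ideal $\fb$ of $\cO_D$.
It is defined from $L$, $\Lrel$ and $\Theta$ alone, so it is constant on
orbits. We compute it in integral coordinates, with $T$ normalized as in
\eqref{eq:T}.

\textbullet\enspace\textbf{Gothic case.} Let $\fb$ be the annihilator of
the cokernel of $\Theta\colon\operatorname{Hom}(L,\Z)\to L$. The image
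of this map has basis $(p,q,6\gamma,6\sigma)$, and contains $TL$. So
\[
\fb=\bigl(6,\tfrac{e+\sqrt D}2\bigr).
\]
The ideals of norm $6$ correspond in this way to the classes $e$ modulo
$12$ with $e^2\equiv D\bmod24$.

\textbullet\enspace\textbf{Arabesque case.} The position of one zero
relative to the other is the point $\sigma/3$, of order $3$ in
$(L\otimes\Q)/L$. Let $\fb$ be its annihilator, that is
$\{u\in\cO_D:u\Lrel\subset L\}$. Since $T\sigma=cp+dq$,
\[
\fb=\bigl(3,\tfrac{e+\sqrt D}2\bigr)\ \text{ if }c\equiv d\equiv0\bmod3,
\qquad \fb=3\cO_D\ \text{ otherwise.}
\]
The ideals of norm $3$ correspond to the classes $e$ modulo $6$ with
$e^2\equiv D\bmod12$. There are $1+\bigl(\frac D3\bigr)$ of them.

\begin{Proposition}\label{prn:values}
For large $D$, every ideal listed in Theorem~\ref{thm:G} or
Theorem~\ref{thm:A} is the invariant of an eigenform in the
corresponding locus.
\end{Proposition}

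\subsection{One orbit for each ideal}

Let $\Gamma$ be the monodromy group of $L$ over $\cM^\circ$, computed in
the trivialization of $L$ over the connected set $\cP^\circ$. It acts on
$\cT$ by conjugation. For given $D$, write $[c,e]$ for the element of
$\cT$ with integral coordinates
\[
(1,\ 0,\ c,\ (D-e^2)/4t,\ e).
\]

\begin{Proposition}\label{prn:normal}
The operator of an eigenform $S(\xi)$ is $\Gamma$-conjugate to some
$[c,e]$. Two such operators with the same $D$ and the same $\fb$ are
$\Gamma$-conjugate.
\end{Proposition}

Conjugate operators need not, a priori, belong to the same orbit. The
next two statements close this gap.

\begin{Proposition}\label{prn:reduce}
Let $U\subset\cP^\circ$ be open and nonempty. All but finitely many
orbits of eigenforms have the following two properties.\\
\textbullet\enspace The orbit meets $S(\cP^\circ)$.\\
\textbullet\enspace If it contains a surface $S(\xi_0)$ with operator
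$T$, and $\varphi\in\Gamma$, then it contains a surface $S(\xi)$ with
$\xi\in U$ whose operator is congruent to $\varphi T\varphi^{-1}$ modulo
$72\,\cT$.
\end{Proposition}

\begin{Proposition}\label{prn:link}
Let $\varepsilon=10^{-4}$ and let $D$ be large. Consider two eigenforms
$S(\xi_1)$, $S(\xi_2)$ of discriminant $D$. Suppose that their flat
coordinates are congruent modulo $72$, and that both satisfy
\[
(a,b)\equiv(1,0)\bmod6,\qquad |a|,\,|b|,\,|e|\leqslant\varepsilon\sqrt D .
\]
Then they lie in the same orbit.
\end{Proposition}

\subsection{Countings}

\begin{Proposition}\label{prn:count}
Let $D=m^2$. An orbit of discriminant $D$ that meets $S(\cP^\circ)$
contains reduced square-tiled surfaces. Their number $n$ of squares is
given by the invariant.\\
\textbullet\enspace In the gothic case, the ideals correspond
bijectively to the divisors $f$ of $6$ that are prime to $m$, and
$n=2mf$.\\
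\textbullet\enspace In the arabesque case, $n=2m$ for one ideal and
$n=6m$ for the others.
\end{Proposition}

\section{Proof of main theorems}

\subsection{Values of the invariant}

We prove Proposition~\ref{prn:values}. By \S\,\ref{sec:inv}, each listed
ideal is attached to some $[c,e]$ with $c\in\{0,1\}$ and
$0\leqslant e<12$. This element of $\cT$ is primitive. By
\eqref{eq:change} its flat coordinates have the same $a$, $b$ and $e$.
For large $D$ we have $|e|<\sqrt D$ and $\lambda>3$. Then
$\gamma=\alpha/\lambda$, so the slits are embedded and disjoint. \qed

\subsection{Elements of the monodromy group}

Let $\varphi$ be a linear substitution of $\alpha,\beta,\gamma,\delta$.
Suppose that
\[
S(\varphi\alpha,\varphi\beta,\varphi\gamma,\varphi\delta)
=S(\alpha,\beta,\gamma,\delta)
\]
on a nonempty open set. A path in $\cP^\circ$ between two such
parameters projects to a loop in $\cM^\circ$. Its monodromy is
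$\varphi^{\pm1}$, so $\varphi\in\Gamma$.

Normalize the symplectic form by $\langle p,q\rangle=t$ and
$\langle\gamma,\sigma\rangle=1$. For $x\in\Q$ put
$\tau_u^x(v)=v+x\langle v,u\rangle u$, and write $\tau_u=\tau_u^1$. For
$\varphi\in\Gamma$ we have
$\varphi\tau_u^x\varphi^{-1}=\tau_{\varphi u}^x$.

The group $\Gamma$ contains the allowed changes of basis of $\Lambda$.
It contains $\tau_\gamma^\ell$, which is $\delta\mapsto\delta-\gamma$.
It also contains $\tau_\kappa$. Indeed $\tau_\kappa$ fixes $\rho$,
$\beta$ and $\kappa$, and sends $\gamma$ to $\gamma+2\kappa$ (gothic) or
$\gamma+\kappa$ (arabesque). So Proposition~\ref{prn:second} applies
when $\beta$ is short and $\gamma\wedge\beta$, $\kappa\wedge\beta$,
$\rho\wedge\beta$ are positive.

The symmetry of the cyclic forms gives one more element, computed in
appendix~\ref{app}.

\begin{Lemma}\label{lem:r}
There is $r\in\Gamma$ such that\\
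\textbullet\enspace $r\alpha=3\beta+3\gamma-\alpha$,
$r\gamma=3\sigma-\gamma-\alpha$ and $r\sigma=\kappa$, in the gothic
case;\\
\textbullet\enspace $r\beta=\sigma+\beta-2\alpha$, in the arabesque
case.
\end{Lemma}

\begin{Lemma}\label{lem:gens}
The group $\Gamma$ contains $\tau_\sigma$ and $\tau_\gamma^\ell$. It
contains the group $\SLZ$ acting on $(p,q)$ and fixing $\gamma,\sigma$.
It contains the map
\[
H\colon\ (p,q,\gamma,\sigma)\mapsto(p+t\sigma,\ q,\ \gamma+q,\ \sigma).
\]
\end{Lemma}

\begin{proof}
We have $H=\tau_{\sigma+q}\tau_\sigma^{-1}\tau_q^{-1}$. So it suffices
to find $\tau_\sigma$, $\tau_{\sigma+q}$ and the copy of $\SLZ$.

\emph{Gothic case.} First, $\tau_\sigma=r^{-1}\tau_\kappa r\in\Gamma$.
With $\tau_\gamma$ it generates $\SLZ$ acting on $(\gamma,\sigma)$.

The changes of basis $\beta\mapsto\beta-\alpha$ and
$\alpha\mapsto\alpha+2\beta$ are $\tau_p^{1/6}$ and $\tau_\beta^{1/3}$.
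Now $\tau_\beta^{1/3}(rp)=rp-2\beta=q-p$, so $\tau_{q-p}^{1/6}\in\Gamma$.
With $\tau_p^{1/6}$ it generates $\SLZ$ acting on $(p,q)$.

Finally, the two copies of $\SLZ$ take $r\gamma=(3\sigma-\gamma)-p$ to
$\sigma+q$. So $\tau_{\sigma+q}$ is conjugate in $\Gamma$ to
$\tau_\gamma$.

\emph{Arabesque case.} The copy of $\SLZ$ consists of the changes of
basis of $\Lambda$. It contains $\tau_\beta$, and takes $r\beta$ to
$\sigma+q$. So $\tau_{\sigma+q}\in\Gamma$. Since $\kappa=\sigma+2q$ and
$\langle\sigma,q\rangle=0$, we have
$\tau_\sigma=\tau_{\sigma+q}^2\,\tau_\kappa^{-1}\,\tau_q^2$.
\end{proof}

\subsection{Normal forms}\label{sec:normal}

We prove Proposition~\ref{prn:normal}, in integral coordinates. By
Lemma~\ref{lem:gens} and \eqref{eq:T}, the following operations and
their inverses preserve the $\Gamma$-conjugacy class:\\
\textbullet\enspace multiplying the matrix on the right by an element of
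$\SLZ$;\\
\textbullet\enspace adding the second row to the first, or $\ell$ times
the first to the second;\\
\textbullet\enspace the change of basis $H$, which gives
$(a,\ b+e+tc,\ c,\ d,\ e+2tc)$.

We start with $ad-bc\neq0$. In the arabesque case this follows from
\S\,\ref{sec:param}. In the gothic case we arrange it as follows. A
zero determinant means $e=\pm\sqrt D$. The first row is nonzero by
\eqref{eq:eigen}, so row and column operations make $c\neq0$. One of
$e+2tc$, $e-2tc$ then differs from $\pm\sqrt D$, and we apply $H$ or
$H^{-1}$.

By a column operation make $c=0$, so that $ad\neq0$. Powers of $H$ now
add multiples of $e$ to $b$ and change nothing else. Since
$\gcd(a,b,d,e)=1$, we can make $\gcd(a,b,d)=1$. By the Chinese remainder
theorem, adding a suitable multiple of the second row makes the first
row nonzero modulo every prime dividing $ad$. The first row is then
primitive, and a column operation turns it into $(1,0)$. We have reached
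some $[c,e]$.

Put $d=(D-e^2)/4t$. Then $[c,e]$ is conjugate to each of
\[
[c+\ell,e],\qquad[c+d,e],\qquad[c,e+2tc].
\]
For the last one, apply $H$ and then clear $b$ by a column operation.

In the gothic case $\ell=1$, so we may take $c=1$. The class then
depends only on $e$ modulo $12$, that is, on $\fb$.

In the arabesque case with $c\equiv d\equiv0\bmod3$, we may take $c=3$.
The class then depends only on $e$ modulo $6$, that is, on $\fb$.

In the remaining case $\fb=3\cO_D$, and we can reach $c=\pm1$. Then $e$
can be given any value with the parity of $D$. Fix one such value with
$e^2\not\equiv D\bmod3$. For this value $3\nmid d$, so all the $[c,e]$
are conjugate. \qed

\subsection{Reduction to an open set and a congruence class}

\begin{Lemma}\label{lem:dense}
Let $\cM'\to\cM^\circ$ be a connected finite covering to which the
action of $\GL$ lifts. Every nonempty open subset of $\cM'$ meets all
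but finitely many orbits.
\end{Lemma}

\begin{proof}
Let $W$ be the union of the orbits that meet the open set. It is open,
so its boundary $\partial W$ is closed, invariant and nowhere dense. The
covering is finite, so the image of $\partial W$ in $\cM^\circ$ has the
same three properties.

By Lemma~\ref{lem:EMM} this image is a finite union of closed orbits.
Hence so is $\partial W$. It has real codimension $4$, so
$\cM'\smallsetminus\partial W$ is connected. As $W$ is open and closed
in this set, it is all of it.
\end{proof}

We prove Proposition~\ref{prn:reduce}. The first property is the lemma
for $\cM'=\cM^\circ$.

For the second, let $L_0$ be the fixed lattice with basis
$(p,q,\gamma,\sigma)$. Consider the pairs formed by a surface in
$\cM^\circ$ and an isomorphism $L/72L\to L_0/72L_0$. They form a finite
covering of $\cM^\circ$. The action lifts, because a surface and its
image under a matrix are canonically homeomorphic. The trivialization of
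$L$ over $\cP^\circ$ lifts $S$ to a map $S'$ into one component $\cM'$.

By definition of $\Gamma$, the pair $(S(\xi_0),\varphi)$ lies in $\cM'$.
Along its orbit the operator, read in $L_0/72L_0$ modulo scalars, is
constantly $\varphi T\varphi^{-1}$. By Lemma~\ref{lem:dense}, only
finitely many orbits of $\cM'$ miss $S'(U)$. Discard their projections.
In all other cases we find the required $\xi\in U$. \qed

\subsection{Linking congruent surfaces}

We prove Proposition~\ref{prn:link}, in flat coordinates. Under moves A
and B the first row stays congruent to $\pm(1,0)$ modulo $6$. The first
two steps are applied to each quintuple separately.

\subsubsection{First step: clearing $b$}

Let $g=\gcd(a,b)$. It is prime to $6$, and $(a,b)/g\equiv\pm(1,0)$
modulo $6$. By move A we make the first row $(g,0)$.

Move A can now add to $c$ any multiple of $6d$ or of $6g$, changing
nothing else. With the first kind, we make $c$ prime to every prime that
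divides $g$ but not $d$. With the second kind, we make
$0<c\leqslant6g$. We obtain:
\begin{equation}\label{eq:content}
\text{every prime dividing $a$ and $c$ also divides $b$ and $d$.}
\end{equation}

\subsubsection{Second step: making the first column primitive}

Apply move B, adding six times the second row to the first. The new
quintuple has
\[
a'=g+6c,\qquad b'=6d^*,\qquad c'=c,\qquad e'=e+12sc .
\]
Since $g\leqslant\varepsilon\sqrt D$, we have
$0<a'\leqslant37\varepsilon\sqrt D$ and
$|e'|\leqslant217\varepsilon\sqrt D$. Both quintuples are small, so
Lemma~\ref{lem:B} applies.

A prime dividing $a'$ and $c'$ divides $g$ and $c$. So it is at least
$5$, and it divides $a,b,c,d$ by \eqref{eq:content}. By primitivity it
does not divide $e$. Modulo this prime, $b'\equiv6je\not\equiv0$. Hence
the four entries of the new matrix are coprime.

Repeat the first step. By \eqref{eq:content} we reach a quintuple with
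\[
\gcd(a,c)=1,\qquad0<a\leqslant37\varepsilon\sqrt D,\qquad
|e|\leqslant217\varepsilon\sqrt D .
\]

\subsubsection{Third step: reaching a common value of $e$}

Index the two resulting quintuples by $i=1,2$, with $e_1\geqslant e_2$.
Since $12s$ divides $72$, we have $e_1\equiv e_2\bmod12s$. The integers
$N_i=(D-(e_i^*)^2)/4k$ lie between $1$ and $D$. For integers $x$ with
$0\leqslant x<\varepsilon\sqrt D$, put
\[
a_1(x)=a_1+6x,\qquad a_2(x)=a_2+\frac{e_1-e_2}{2s}+6x .
\]
Then $a_i(x)\equiv a_i\bmod6$, and $e_i^*+2sa_i(x)=e_1+12sx$ for both
values of $i$.

We claim that some $x$ makes $a_i(x)$ prime to $N_i$ for both $i$. The
primes $2$ and $3$ never divide $a_i(x)$. Let $\nu$ be the number of
other primes dividing $N_1N_2$. Each of them excludes at most two
residue classes of $x$. By inclusion and exclusion, the number of
suitable $x$ is at least
\[
(3/5)^\nu\,\varepsilon\sqrt D-3^\nu .
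\]
Since $N_1N_2\leqslant D^2$, we have $\nu=O(\log D/\log\log D)$. So this
number is positive for large $D$. Fix a suitable $x$.

Choose $c_i'$ congruent to $c_i$ modulo $6$ and to $1$ modulo $a_i(x)$.
Some element of $\Gamma(6)$ takes the primitive column $(a_i,c_i)$ to
$(a_i(x),c_i')$. Apply the corresponding move B. The result has
$0<a\leqslant152\varepsilon\sqrt D$ and
$|e|\leqslant253\varepsilon\sqrt D$. It is small, so the orbit is
preserved.

The two quintuples now have the same $e$. Their first rows are
primitive, because by \eqref{eq:dual} a common factor of $a$ and $b$
divides $N_i$.

\subsubsection{End of proof}

The two matrices have the same determinant, and are congruent modulo $6$
up to sign. By move A we make them congruent, and then make their first
rows equal. This row is primitive, so the second rows differ by an
integer multiple of it. By the congruence, the multiple is divisible by
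$6$. One more move A makes the quintuples equal. \qed

\subsection{Proof of Theorems~\ref{thm:G} and \ref{thm:A}}

Let $U\subset\cP^\circ$ be defined by two conditions. The real
coordinates of $\gamma$ in the basis $(\alpha,\beta)$ are less than
$\varepsilon$ in absolute value, and
\[
\frac{1-\varepsilon}{1+\varepsilon}
<\frac{k\,\gamma\wedge\eta}{\alpha\wedge\beta}
<\frac{1+\varepsilon}{1-\varepsilon}.
\]
This set is open and nonempty. By \eqref{eq:eigen} and \eqref{eq:ratio},
an eigenform in $S(U)$ has flat coordinates with
$|a|,|b|,|e|\leqslant\varepsilon\sqrt D$.

Take $D$ so large that Propositions~\ref{prn:values} and \ref{prn:link}
apply, that no orbit outside $\cM^\circ$ has discriminant $D$, and that
no exception to Proposition~\ref{prn:reduce} does.

Consider two orbits of discriminant $D$ with the same ideal. Both meet
$S(\cP^\circ)$. By Proposition~\ref{prn:normal}, their operators are
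$\Gamma$-conjugate to the same $[c,e]$. By Proposition~\ref{prn:reduce},
each orbit contains a surface of $S(U)$ whose operator is congruent to
$[c,e]$ modulo $72$. By \eqref{eq:change}, these two surfaces satisfy
the hypotheses of Proposition~\ref{prn:link}. So the orbits coincide.

Thus $\fb$ separates orbits, and it takes all the listed values by
Proposition~\ref{prn:values}. The numbers of ideals are read from
\S\,\ref{sec:inv}. Finally, the subcurves $G_D(\fb)$ of \cite{MoTT} are
nonempty, partition the components of $G_D$, and are as many as these
components. So each is irreducible. \qed

\section{Proof of countings}

\subsection{Number of squares}

We prove Proposition~\ref{prn:count}. The group $\Gamma$ preserves $L$,
$\Lrel$ and $\Theta$. By Proposition~\ref{prn:normal} we may therefore
compute in a basis $(p,q,\gamma,\sigma)$ in which
Lemma~\ref{lem:lattice} holds and the operator is $[c,e]$.

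The numbers $\lambda=(m+e)/2$ and $\mu=(m-e)/2$ are integers, and
$\lambda\mu=td$. By \S\,\ref{sec:normal} we may take $e\neq-m$, so that
$\lambda\neq0$. The periods satisfy
\[
p=\lambda\gamma,\qquad\sigma=c\gamma+(\mu/t)\,q .
\]
So the relative periods form a lattice, and $\Theta$ takes the value
$m\,\gamma\wedge q$. The number $n$ is the area divided by the covolume
of this lattice.

In the gothic case, the lattice is generated by $\gamma$,
$\lambda\gamma/2$, $q/2$ and $\mu q/6$. Hence
\[
n=2mf,\qquad f=\frac{6}{\gcd(2,\lambda)\gcd(3,\mu)} .
\]
The ideals correspond to the classes $\lambda$ modulo $6$ with
$\lambda(m-\lambda)\equiv0$. Consider each of the primes $2$ and $3$. If
it divides $m$, there is one solution modulo that prime, and the prime
does not divide $f$. Otherwise there are two solutions, and the prime
divides $f$ for exactly one of them.

In the arabesque case, the area is $2m\,\gamma\wedge q$, and the lattice
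is generated by $\gamma$, $q$ and $(c\gamma+\mu q)/3$. So $n=2m$ if
$c\equiv\mu\equiv0\bmod3$, and $n=6m$ otherwise. The first case is that
of the ideal of norm $3$ with $e\equiv m\bmod6$. \qed

\subsection{Number of orbits}

We prove Corollary~\ref{cor:sts}. On a square-tiled surface, the plane
spanned by $\operatorname{Re}\omega$ and $\operatorname{Im}\omega$ is
rational. So the surface is an eigenform of square discriminant. The
reduced square-tiled surfaces in its $\GL$-orbit form one $\SLZ$-orbit,
since a matrix relating two of them preserves $\Z^2$.

All but finitely many orbits meet $S(\cP^\circ)$, and these have
$n\leqslant12m$. So the main theorems apply when $n$ is large.

In the gothic case we count the factorizations $n/2=mf$ with $f\mid6$
and $\gcd(f,m)=1$. The factor $f$ may be even exactly when
$n\equiv4\bmod8$. It may be divisible by $3$ exactly when
$n\equiv\pm3\bmod9$.

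In the arabesque case, $m=n/2$ gives one orbit. If $6\mid n$, then
$m=n/6$ gives two more when $3\nmid m$, and one more when $3\mid m$.
\qed

\appendix

\section{From cyclic forms to slit tori}\label{app}

We prove Proposition~\ref{prn:model} and Lemma~\ref{lem:r}. A polygon is
written as the list of its side vectors, in counterclockwise order.

\subsection{Hexagons}

Consider complex sequences $x_\nu,y_\nu,z_\nu$, indexed by $\Z/6\Z$,
with
\[
x_{\nu+1}=x_\nu+x_{\nu+2},\qquad y_{\nu+1}=y_\nu+y_{\nu+2},\qquad
x_\nu+y_\nu+z_\nu=0 .
\]
They change sign when $\nu$ increases by $3$, and they form a space $V$
of dimension $4$. Let $\zeta=e^{i\pi/3}$. The sequences with
$x_\nu=\zeta^\nu x_0$ and $y_\nu=\zeta^\nu y_0$ form a plane $E$, and
$V=E\oplus\overline E$. We work near the point of $E$ where
\[
x_0=e^{-5\pi i/12},\qquad y_0=e^{5\pi i/12}.
\]

Take the six triangles $\Delta_\nu=(-x_\nu,-y_\nu,-z_\nu)$ and the two
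hexagons $(x_0,\dots,x_5)$ and $(y_0,\dots,y_5)$. In the gothic case,
add the hexagon $(z_0,\dots,z_5)$. In the arabesque case, add the
triangles $(z_0,z_2,z_4)$ and $(z_1,z_3,z_5)$. Glue each side $x_\nu$,
$y_\nu$, $z_\nu$ to the corresponding side of $\Delta_\nu$. Call the
resulting surface $X$.

For parameters in $E$, the rotation by $\zeta$ acts on $X$. The quotient
is a triangle with a cone glued along each side. It is a sphere with
cone angles $(\pi/3,\pi/3,\pi/3,3\pi)$ or
$(\pi/3,\pi/3,2\pi/3,8\pi/3)$. So $X$ is a cyclic form of the required
type.

Some local branch of $\cM$ therefore contains an open subset of $E$.
This branch is linear and defined over $\R$, so it contains
$E\oplus\overline E$. Thus $X\in\cM$ for all parameters in $V$ near the
base point.

\subsection{Cutting and pasting}

Cut the $x$-hexagon along its long diagonal parallel to $x_1$, and the
$y$-hexagon along its long diagonal parallel to $y_2$. Glue the halves
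$(x_0,x_1,x_2,-2x_1)$ and $(y_4,y_5,y_0,2y_2)$ to $\Delta_0$,
$\Delta_2$, $\Delta_4$ along $x_0,x_2,y_0,y_4$. This gives the polygon
\[
R=(2y_2,\ -z_4,\ -x_4,\ y_5,\ -z_0,\ x_1,\ -y_2,\ -z_2,\ -2x_1).
\]
The other two halves and $\Delta_1,\Delta_3,\Delta_5$ give $-R$. Put
\[
\gamma=x_1-y_2,\qquad\delta=-y_2,\qquad
R_0=(z_1,\ \gamma,\ z_3,\ \gamma,\ z_5,\ -2\gamma).
\]

At the base point, $\gamma$ and $z_3$ are positive reals,
$\delta=e^{i\pi/12}$, and $R_0$ is a trapezoid. The polygon $R$ is $R_0$
with three triangles attached on the outside. There is a copy of
$(x_1,-y_2,-\gamma)$ under each side $\gamma$, and a triangle twice as
large above the side $-2\gamma$. This description persists near the base
point.

In $X$, these triangles pair up with those of $-R$. The large ones form
a tube $(2\gamma,2\delta)$. The first small triangle of $R$ and the
second of $-R$ form a tube $(\gamma,\delta)$, and so do the two others.
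It remains to identify the complement of the tubes.

\emph{Gothic case.} Place the $z$-hexagon with its vertices at the
points $z_\nu$. Attach $R_0$ along its side $z_0$, which goes from $z_4$
to $z_5$, and attach $-R_0$ symmetrically. The boundary of the union
consists of the three broken lines
\[
(z_5,\gamma,z_5),\qquad(-2\gamma),\qquad(z_1,\gamma,z_1)
\]
and their opposites. Their midpoints are $z_4+\gamma/2$, $z_4+z_5$ and
$z_5-\gamma/2$.

Gluing opposite broken lines gives the torus $\C/\Lambda$, with
\[
\alpha=2(z_4+z_5),\qquad\beta=2z_5-\gamma .
\]
On the $z$-sides this is the gluing of $X$. The other sides are the lips
of slits centered at $(\alpha-\beta)/2$, $\alpha/2$ and $\beta/2$. The
tubes join them as in \S\,\ref{sec:model}.

\emph{Arabesque case.} Attach the triangle $(z_0,z_2,z_4)$ to the side
$z_3$ of $R_0$. The boundary of the union consists of the broken lines
\[
(-\gamma,z_1),\qquad(\gamma,z_2),\qquad(z_4,\gamma),\qquad(z_5,-\gamma).
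\]
Gluing opposite broken lines gives $\C/\Lambda$, with
\[
\alpha=\gamma+z_2,\qquad\beta=\gamma-z_1 .
\]
On the $z$-sides this is again the gluing of $X$. The other sides form a
slit $I_2$ of vector $2\gamma$. The left half of its upper lip is the
second side $\gamma$ of $R_0$, and the right half is the first.

Rotating by $\pi$ gives the torus containing $I_1$, with left and right
exchanged. So the small tubes join left half to left half, and right
half to right half.

In both cases $X=S(\xi)$, and $\xi$ is a system of linear coordinates on
$V$. So the closed analytic subset $S^{-1}(\cM)$ of the connected set
$\cP$ has nonempty interior. It is therefore all of $\cP$. This proves
Proposition~\ref{prn:model}.

\subsection{The rotation}

The substitution $r\colon\nu\mapsto\nu+1$ only relabels the polygons, so
it does not change $X$. It multiplies the base point by $\zeta$, and the
cutting and pasting is equally valid there. So $r\in\Gamma$. From
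$y_1=\delta-\gamma-z_1$ and $y_3=y_2-y_1$ we get
\[
r\gamma=3\delta-\gamma-z_1-z_2,\qquad r\delta=2\delta-\gamma-z_1 .
\]

In the gothic case $-z_1-z_2=\alpha/2$, so
$r\gamma=3\sigma-\gamma-\alpha$. Moreover
\[
r\alpha=2(z_5+z_0)=6z_5-\alpha=3\beta+3\gamma-\alpha,
\qquad r\sigma=2\delta-\gamma+2z_5=\kappa .
\]

In the arabesque case $z_1=\gamma-\beta$ and $z_2=\alpha-\gamma$, so
\[
r\beta=r\gamma-z_2=\sigma+\beta-2\alpha .
\]
This proves Lemma~\ref{lem:r}.

\end{document}
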